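\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gs}{{\mathfrak s}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{kob}[thm]{Key observation}
\numberwithin{equation}{section}

\begin{document}
\title{Intermediate Jacobians of arbitrary hyperk\"ahler manifolds}
\author{Claude}
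\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Let $X$ be a compact irreducible hyperk\"ahler (HK) manifold of dimension $2n\ge 4$. Since $H^{3,0}(X)=0$, the Hodge structure on $H^3(X)$ is that of a compact torus $J^3(X)$ of dimension $b_3(X)/2$. For $X$ of Kummer type one has $(b_2,b_3)=(7,8)$. In that case O'Grady~\cite{OG} proved that $H^2(X)$ embeds in $\bigwedge^2H^1(J^3(X))$ and that, given a polarization $L$, the fourfold $J^3(X)$ is of Weil type and the Kuga--Satake variety $\KS(X,L)$ is isogenous to $J^3(X)^4$. Together with the work of Markman~\cite{Ma}, this has led to the Hodge conjecture for varieties of Kummer type~\cite{FF,WW}.

We ask how much of O'Grady's theorem depends on the deformation type. Voisin~\cite{Vo} showed that the embedding exists whenever $b_3(X)\ne0$. She deduced that in the projective case $J^3(X)$ contains a simple factor of the Kuga--Satake variety, and that $b_3\ge 2^{\lfloor (b_2-1)/2\rfloor}$. In order to identify $J^3(X)$ itself one needs an \emph{upper} bound on $b_3$.

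In dimension $4$ such bounds are due to Guan~\cite{Gu}: for instance $b_3\le 68$ if $b_2=3$, and $b_3\le 60$ if $b_2=4$. In dimension $6$ one has $b_3=0$ if $b_2\ge 19$, see~\cite{FWWZ}. Kim and Laza~\cite{KL} showed that a conjecture of~\cite{GKLR} would force $b_2\le 7$ when $b_3\ne 0$. Very recently, Lagrangian fibrations have been used to bound $b_2$ in high dimension~\cite{FWZ}, and a classification of HK manifolds with $b_2\ge5$ along those lines is outlined in~\cite{JS}. Such a classification should cover the cases $b_2\ge 5$ of the results below, but not the cases $b_2\in\{3,4\}$. Our proofs do not use Lagrangian fibrations.

\subsection{Main results}
Every projective HK manifold has $b_2\ge4$ unless $h^{1,1}=1$, and $b_2=3$ is the only other possibility for any HK manifold. Our first result says that, if $b_2\ge 4$, no intermediate Jacobian is larger than O'Grady's.

\begin{thm}\label{thm:one}
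Let $X$ be a HK manifold with $b_2(X)\ge 4$. Then $b_3(X)\le 8$, that is, $\dim J^3(X)\le 4$. If moreover $b_3(X)\neq0$, then $b_2(X)\le 7$, and $b_2(X)=7$ implies $b_3(X)=8$.
\end{thm}

Generalized Kummers attain both bounds in every dimension. From dimension $8$ on, most of the remaining possibilities disappear.

\begin{thm}\label{thm:two}
Let $X$ be a HK manifold of dimension at least $8$, with $b_2(X)\ge4$ and $b_3(X)\ne0$. Then $(b_2(X),b_3(X))$ is either $(7,8)$ or $(6,4)$.
\end{thm}

As a consequence O'Grady's isogeny holds, with the same exponent, without any assumption on the deformation type.

\begin{crl}\label{crl:ks}
Let $(X,L)$ be a polarized HK manifold with $b_3(X)\ne 0$. Suppose that $\dim X\ge 8$ and $b_2(X)\ge4$, or that $b_2(X)\ge7$. Then $\KS(X,L)$ is isogenous to $J^3(X)^4$. Moreover, either $b_2(X)=6$ and $J^3(X)$ is an abelian surface, or $b_2(X)=7$ and $J^3(X)$ is a fourfold of Weil type for the field $\QQ(\sqrt{-\delta\, q_X(L)})$. Here $\delta$ is the determinant of the Beauville--Bogomolov--Fujiki form $q_X$.
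\end{crl}

Our last result has no hypothesis on $b_2$. It is of interest when $b_2=3$.

\begin{thm}\label{thm:three}
Let $X$ be a HK manifold of dimension $2n\ge 6$. Then $b_3(X)\le 4n+4$.
\end{thm}

One would like to prove that $b_3\ne0$ always implies $(b_2,b_3)=(7,8)$. We fall short of this in three respects. We do not exclude $(6,4)$, the proof of Theorem~\ref{thm:two} does not apply in dimensions $4$ and $6$, and for $b_2=3$ our bound depends on the dimension.

All three theorems rest on the following fact, proved in Proposition~\ref{prp:quartic}.

\begin{kob}
Through the symplectic form, a class $x\in H^{2,1}(X)$ defines $D_x\in H^1(X,\mathcal{E}nd\,\Omega^1_X)$. For the natural Hermitian norms, the norm of $D_x^2\in H^2(X,\Sym^2\Omega^1_X)$ is an explicit constant times $\|x\|^2$.
\end{kob}

To prove it we evaluate certain integrals containing $c_2(X)$ twice, before and after complex conjugation. The contraction calculus is that of Rozansky--Witten theory, see Kapranov~\cite{Ka}, Hitchin--Sawon~\cite{HS} and Roberts--Willerton~\cite{RW}. The idea of exploiting classes killed by the Atiyah bracket is due, for $H^{1,1}(X)$, to Nieper~\cite{Ni}. Positivity comes from Verbitsky's Hodge theory for hyperholomorphic bundles~\cite{Ve}.

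\subsection{Organization of the paper}
Section~\ref{sec:calc} collects the tools. The Key observation and Theorem~\ref{thm:one} are proved in Section~\ref{sec:size}. Section~\ref{sec:eight} contains the proofs of Theorem~\ref{thm:two} and Corollary~\ref{crl:ks}, and Section~\ref{sec:curv} that of Theorem~\ref{thm:three}.

\subsection{Conventions}
Throughout, $X$ is a HK manifold of dimension $2n\ge4$ with $b_3(X)\ne 0$. We write $H^{p,q}=H^q(X,\Omega^p_X)$ and $c=c_2(X)$.

A $(0,q)$-form with values in $(\Omega^1_X)^{\otimes r}$ has parity $q+r$, and we follow the Koszul sign rule. Thus a multilinear identity may be checked on even arguments, the odd ones having been multiplied by auxiliary odd constants.

\section{Contracting cohomology classes}\label{sec:calc}
\subsection{Set up}
Fix a hyperk\"ahler metric. Scale the symplectic form so that $\sigma=\sum_{i=1}^n\theta^{2i-1}\wedge\theta^{2i}$ in suitable local unitary coframes, and let $t:=\ov\sigma$. Holomorphic tensors on $X$ are parallel, and correspond to invariants of $Sp(n)$, see~\cite{Be}. In particular $H^{0,*}=\CC[t]/(t^{n+1})$ and $H^0(X,\Sym^2\Omega^1_X)=0$. \emph{For $l\le n$ we identify $\lambda t^l\in H^{0,2l}$ with the number $\lambda$.} We will constantly use that $H^{0,q}=0$ for odd $q$.

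Let $\Lambda\colon\Omega^p_X\to\Omega_X^{p-2}$ be contraction with the bivector dual to $\sigma$, normalized by $\Lambda\sigma=n$. For forms $w,w'$ of type $(1,*)$ and $u$ of type $(2,*)$, let
\[
\la w,w'\ra:=\Lambda(ww'),\qquad D_u(w):=\Lambda(uw)-\Lambda(u)w .
\]
The pairing $\la\,,\ra$ is supersymmetric. The map $u\mapsto D_u$ identifies $\Omega^2_X$ with the bundle of self-adjoint endomorphisms of $\Omega^1_X$. The skew-adjoint endomorphisms form a bundle $\gs\cong\Sym^2\Omega_X^1$. Let $\str$ be the supertrace. Since $\Omega^1_X$ is odd, we have, for even $w,w'$,
\begin{equation}\label{basic}
\str\Id=-2n,\qquad \str\big(w\la w',\cdot\ra\big)=\la w,w'\ra,\qquad D_{ww'}=w\la w',\cdot\ra+w'\la w,\cdot\ra .
\end{equation}
All these operations commute with $\ov\partial$, hence pass to cohomology.

\subsection{Two ways of computing an integral}
For $u\in H^{2k,*}$, let $[u]:=\Lambda^k u/k!\in H^{0,*}$.

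\begin{lmm}[Wick's formula]\label{lmm:wick}
Let $u_1,\dots,u_k\in H^{2,*}$ and $w_1,\dots,w_{2l}\in H^{1,*}$. Then $[u_1\cdots u_kw_1\cdots w_{2l}]$ is a sum, with Koszul signs, over all ways of distributing the factors into oriented cycles $(u_{i_1},\dots,u_{i_r})$ with $r\ge1$, and chains $(w_g,u_{i_1},\dots,u_{i_r},w_h)$ with $g<h$ and $r\ge0$. Each summand is the product of the corresponding factors
\[
\tfrac12\str(D_{u_{i_1}}\cdots D_{u_{i_r}}),\qquad \la w_g,D_{u_{i_1}}\cdots D_{u_{i_r}}w_h\ra .
\]
\end{lmm}
\begin{proof}
The statement is pointwise. We may assume that all factors are even, and by linearity that $u_i=v_iv_i'$ with $v_i,v'_i$ even of type $(1,*)$. The left hand side is then the sum, over all perfect matchings of the $v_i,v'_i,w_g$, of the products of the pairings of matched elements. By~\eqref{basic} so is the right hand side. The factor $\frac12$ appears because the traces count each closed loop once in each direction.
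\end{proof}

\begin{lmm}\label{lmm:conj}
Let $u\in H^{2k,2l}$, where $l\le k$ and $l\le n$. Then
\[
[u]=(n-l)(n-l-1)\cdots(n-k+1)\,\ov{[\ov u]}.
\]
The product is $1$ if $k=l$, and the right hand side is read as $0$ if $k>n$.
\end{lmm}
\begin{proof}
If $k>n$ then $u=0$. Otherwise $u\,\sigma^{n-k}/(n-k)!=(\Lambda^ku/k!)\,\sigma^n/n!$ pointwise, hence
\[
\int_X u\,\sigma^{n-k}t^{n-l}=\frac{(n-k)!}{n!}\,[u]\int_X\sigma^nt^n .
\]
Compare this with the conjugate of the same formula for $\ov u$.
\end{proof}

\subsection{The Atiyah class}
Identify $T_X$ with $\Omega_X^1$ via $\sigma$. The Atiyah class becomes an element $b\in H^1(X,\mathcal{H}om(\Omega^1_X\otimes\Omega^1_X,\Omega^1_X))$. By~\cite{Ka} (see also~\cite{RW}), in cohomology $b$ is a Lie superbracket for which $\la\,,\ra$ is invariant. Its Killing form is the trace of the square of the Atiyah class, i.e.~a non zero constant times $c$. We rescale $b$ so that the Killing form is $\la C\,\cdot,\cdot\ra$, where
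\[
C:=D_c,\qquad \kappa:=[c]=\tfrac12\str C .
\]
We have $\kappa>0$, because $\int_Xc\,(\sigma\ov\sigma)^{n-1}$ is a positive multiple of the squared $L^2$ norm of the curvature~\cite{HS}.

\begin{lmm}\label{lmm:atiyah}
Let $w\in H^{1,*}$ and $u,u'\in H^{2,*}$.
\begin{enumerate}
\item $Cw=0$.
\item $b(D_u\cdot,\cdot)=b(\cdot,D_u\cdot)=D_u\,b(\cdot,\cdot)$.
\item $C$ commutes with $D_u$, and $CD_uD_{u'}=(-1)^{|u||u'|}CD_{u'}D_u$.
\end{enumerate}
\end{lmm}
\begin{proof}
The Atiyah class commutes with morphisms in the derived category, and it vanishes for $\cO_X$. Applying this to $w\colon\cO_X\to\Omega^1_X[q]$ we get $b(\cdot,w)=0$, which gives Item~(1). Applying it to $D_u$ we get $b(\cdot,D_u\cdot)=D_ub$, and Item~(2) follows by skew-symmetry of $b$.

Let $A=D_u$ and $B=D_{u'}$ be even. By Item~(2), $ABb=b(A\cdot,B\cdot)=BAb$. Hence $b((AB-BA)\cdot,\cdot)=0$, and so $C(AB-BA)=0$. Item~(2) also shows that $A$ is self-adjoint for the Killing form. Since it is self-adjoint for $\la\,,\ra$, it commutes with $C$.
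\end{proof}

Item~(3) is the classical argument showing that the centroid of a Lie algebra acts commutatively on the derived algebra.

\subsection{Positivity}
Let $j$ be the composition of complex conjugation with the action on tensors of the complex structure whose K\"ahler form is proportional to $\mathrm{Re}\,\sigma$. It acts antilinearly on $(0,q)$-forms with values in $E=(\Omega^1_X)^{\otimes r}$, with $j^2=(-1)^{q+r}$, and it is compatible with products and contractions. It fixes $\sigma$, $t$ and the curvature tensor, and it changes the sign of the K\"ahler form. Let $(\,,)$ be the pairing on $E$ induced by $\la\,,\ra$, and let $\|\varphi\|^2$ be the mean value over $X$ of $|\varphi|^2$.

\begin{prp}[Verbitsky]\label{prp:hr}
The map $j$ acts on $H^q(X,E)$, compatibly with products and contractions. For $q\le n$, the space $H^q(X,E)$ is the orthogonal direct sum of $tH^{q-2}(X,E)$ and of the space of \emph{primitive} classes, i.e.~those killed by $t^{n-q+1}$. If $\varphi$ is the harmonic representative of a primitive class, then
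\begin{equation}\label{hr}
(\varphi,j\varphi)=\epsilon_{q,r}\frac{(n-q)!}{n!}\|\varphi\|^2,
\end{equation}
where $\epsilon_{q,r}=\pm1$ and $\epsilon_{q+2,r}=-\epsilon_{q,r}$.
\end{prp}

Indeed $E$ is hyperholomorphic, so by~\cite[\S4]{Ve} the $\ov\partial$-Laplacian commutes with $j$ and with multiplication by $t$. What remains is the pointwise Lefschetz decomposition, and~\eqref{hr} is checked on $\ov\theta{}^1\wedge\ov\theta{}^3\wedge\dots\wedge\ov\theta{}^{2q-1}$. We will use the following special cases.

\smallskip
(a) Let $V:=\{e\in H^{1,1}\mid je=-e\}$. This is a real form of $H^{1,1}$, of dimension $d:=b_2(X)-2$, and it contains the K\"ahler class. The form $\la\,,\ra$ is definite on $V$, and positive because it is so on the K\"ahler class. We let $\omega\in V$ be the positive multiple of the K\"ahler class with $\la\omega,\omega\ra=1$.

(b) Let $n\ge3$. A class $w\in H^{1,3}$ is primitive if and only if $\la V,w\ra=0$. If this holds and $jw=-w$, then $\la w,w\ra\le0$.

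(c) All classes in $H^{2,1}$ and in $H^2(X,\gs)$ are primitive. Hence the Hermitian forms $\str(D_xD_{jx})$ on $H^{2,1}$ and
\[
\nu(K):=-\str(K\cdot jK),\qquad K\in H^2(X,\gs),
\]
are definite.

\section{The size of $J^3(X)$}\label{sec:size}
\subsection{A quartic identity}
For $x,x'\in H^{2,1}$, let
\[
N(x,x'):=\ov{\la\ov x,\ov{x'}\ra}.
\]
This is an alternating bilinear form, and $N(jx,jx')=\ov{N(x,x')}$. Given $x_1,x_2,\ldots\in H^{2,1}$, we write $D_i:=D_{x_i}$ and $N_{gh}:=N(x_g,x_h)$.

\begin{prp}\label{prp:quartic}
Let $x_1,x_2\in H^{2,1}$ and $e,e'\in H^{1,1}$. Let $N:=N_{12}$ and $M:=D_1D_2-D_2D_1$. Then the following hold:
\begin{enumerate}
\item $\str(D_1D_2)=2(n-1)N$.
\item $\la e,Me'\ra=-N\la e,e'\ra$.
\item $\str(CM)=-2\kappa N$.
\item $\str(M^2)=-4N^2$ and $\str(D_1^2D_2^2)=-2N^2$.
\item If $n\ge3$ then $\la e,\Theta e\ra=0$, where $\Theta:=2M^2+D_1MD_2-D_2MD_1$.
\end{enumerate}
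\end{prp}
\begin{proof}
Let $y_i:=\ov{x_i}\in H^{1,2}$. In each case we apply Lemma~\ref{lmm:conj}, and we expand both sides by Lemma~\ref{lmm:wick}. Cycles and chains of odd degree contribute zero. So do chains containing $c$, by Item~(1) of Lemma~\ref{lmm:atiyah}. The classes $x_1x_2$, $x_1x_2ee'$ and $c\,x_1x_2$ give, respectively,
\begin{align*}
\tfrac12\str(D_1D_2)&=(n-1)N,\\
(n-1)N\la e,e'\ra+\la e,Me'\ra&=(n-2)N\la e,e'\ra,\\
(n-1)N\kappa+\tfrac12\str(CM)&=(n-2)N\kappa .
\end{align*}
This proves Items~(1), (2) and~(3).

Since $M$ is self-adjoint, $M=D_u$ for some $u\in H^{2,2}$. By Item~(1) we have $[u]=2(n-1)N$, and
\begin{equation}\label{uxx}
[u\,x_1x_2]=2(n-1)^2N^2+\tfrac12\str(M^2).
\end{equation}
We claim that
\begin{equation}\label{uxxbis}
[u\,x_1x_2]=2n(n-2)N^2 .
\end{equation}
For $n=2$ both sides vanish. Suppose that $n\ge3$, and let $\beta:=\ov{[\ov u\,y_1y_2]}$, so that $[u\,x_1x_2]=(n-2)\beta$.

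We expand $[c\,u\,x_1x_2]$. By Item~(3) of Lemma~\ref{lmm:atiyah}, the odd elements $D_1,D_2$ anticommute and have square zero in any product containing $C$. Hence the cycles of length $4$ contribute zero, and
\begin{align*}
[c\,u\,x_1x_2]&=\kappa[u\,x_1x_2]+\tfrac12\str(CM)\big([x_1x_2]+[u]\big)\\
&=\kappa\big((n-2)\beta-3(n-1)N^2\big).
\end{align*}
On the other hand
\[
[c\,\ov u\,y_1y_2]=\kappa[\ov u\,y_1y_2]+\tfrac12\str(CD_{\ov u})\la y_1,y_2\ra .
\]
Lemma~\ref{lmm:conj}, applied to $u$ and to $cu$, shows that $\str(CD_{\ov u})$ is the conjugate of $\str(CM)$. Applying the same lemma to $c\,u\,x_1x_2\in H^{8,6}$, we get
\[
\kappa\big((n-2)\beta-3(n-1)N^2\big)=(n-3)\,\kappa\,(\beta-N^2).
\]
Since $\kappa\ne0$, it follows that $\beta=2nN^2$. This proves~\eqref{uxxbis}, and then $\str(M^2)=-4N^2$ by~\eqref{uxx}. A cyclic rotation of four odd factors changes the sign of the supertrace, hence $\str(M^2)=2\str(D_1^2D_2^2)$. Item~(4) follows.

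Lastly, consider $u\,x_1x_2e^2\in H^{8,6}$. We have
\begin{align*}
[u\,x_1x_2e^2]&=\la e,e\ra[u\,x_1x_2]+\la e,Me\ra\big([x_1x_2]+[u]\big)+\la e,\Theta e\ra\\
&=(n-3)(2n-1)N^2\la e,e\ra+\la e,\Theta e\ra .
\end{align*}
Lemma~\ref{lmm:conj}, applied to $ue^2$, shows that $\la\ov e,D_{\ov u}\ov e\ra$ is the conjugate of $\la e,Me\ra$. Hence the same lemma gives
\[
[u\,x_1x_2e^2]=(n-3)\big(\la e,e\ra\beta+\la e,Me\ra N\big)=(n-3)(2n-1)N^2\la e,e\ra .
\]
This proves Item~(5).
\end{proof}

By Item~(1) and~(c), there is a sign $\eta$ such that $\eta N(x,jx')$ is a positive definite Hermitian form on $H^{2,1}$. In particular $N$ is symplectic. We let
\[
\dim H^{2,1}=2a,\qquad\text{so that}\qquad b_3(X)=4a.
\]
Item~(4) gives $\nu(D_x^2)=2N(x,jx)^2$. This is the Key observation, and it shows that $\nu$ is \emph{positive} definite. Letting $K_{gh}:=D_gD_h+D_hD_g\in H^2(X,\gs)$ and polarizing Item~(4), we get
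\begin{equation}\label{polar}
\str(K_{12}K_{34})=-4(N_{13}N_{24}+N_{14}N_{23})\qquad\forall\, x_1,\dots,x_4\in H^{2,1}.
\end{equation}

\subsection{Clifford relations}\label{subsec:cliff}
For $e\in V$, define $\gamma_e\colon H^{2,1}\to H^{1,2}$ and $\gamma_e^\dagger\colon H^{1,2}\to H^{2,1}$ by
\[
\gamma_ex:=D_xe,\qquad \la\gamma_ex,y\ra=-\tfrac12N(x,\gamma_e^\dagger y).
\]
Both maps anticommute with $j$, and
\begin{equation}\label{ede}
\la e,D_xD_{x'}e'\ra=\la\gamma_ex,\gamma_{e'}x'\ra=-\tfrac12N(x,\gamma_e^\dagger\gamma_{e'}x').
\end{equation}
Thus Item~(2) of Proposition~\ref{prp:quartic} reads $\gamma_e^\dagger\gamma_{e'}+\gamma_{e'}^\dagger\gamma_e=2\la e,e'\ra$. Since $h^{2,1}=h^{1,2}$, we have $\gamma_e^\dagger=\gamma_e^{-1}$ for every unit vector $e$.

Fix an orthonormal basis $e_1=\omega,e_2,\dots,e_d$ of $V$, and let
\[
\Gamma_r:=\gamma_{e_1}^\dagger\gamma_{e_r},\qquad 2\le r\le d .
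\]
The $\Gamma_r$ anticommute with each other, have square $-\Id$, preserve $N$, and commute with $j$. If $d\ge2$, let $S_+$ be the $i$-eigenspace of $\Gamma_2$. It is $N$-isotropic and $H^{2,1}=S_+\oplus jS_+$, so that $\dim S_+=a$.

For $e,e'\in V$, let
\[
e\curlywedge e':=e\la e',\cdot\ra-e'\la e,\cdot\ra\in H^2(X,\gs).
\]
By~\eqref{basic}, the classes $e_r\curlywedge e_s$ with $r<s$ are $\nu$-orthogonal, and $\nu(e_r\curlywedge e_s)=2$. They are fixed by $j$, and
\begin{equation}\label{test}
\str\big(K\cdot(e\curlywedge e')\big)=-2\la e,Ke'\ra\qquad\forall\,K\in H^2(X,\gs).
\end{equation}

\subsection{Proof of the first main result}\label{subsec:first}
By hypothesis $d\ge2$. Let $x_1,x_3,\dots,x_{2a-1}$ be an orthonormal basis of $S_+$, and let $x_{2k}:=\eta\,jx_{2k-1}$. Then $x_1,\dots,x_{2a}$ is a symplectic basis for $N$, with $N_{2k-1,2k}=1$. Let
\[
K:=K_{12}+K_{34}+\dots+K_{2a-1,2a}.
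\]
We have $jK=-K$, hence $\nu(K)=\str(K^2)=4a$ by~\eqref{polar}. By~\eqref{ede} we have $\la e_1,Ke_2\ra=ia$. Therefore~\eqref{test} and the Cauchy--Schwarz inequality give
\[
4a^2=\big|\str(K\cdot(e_1\curlywedge e_2))\big|^2\le\nu(K)\,\nu(e_1\curlywedge e_2)=8a .
\]
Thus $a\le2$, i.e.~$b_3(X)\le8$.

The space $H^{2,1}$ is a module over the Clifford algebra generated by $\Gamma_2,\dots,\Gamma_d$, hence $2^{\lfloor(d-1)/2\rfloor}$ divides $2a$. It follows that $d\le4$ if $a=1$, and $d\le6$ if $a=2$. If $d=6$ the module is irreducible, so the central element $\Gamma_2\cdots\Gamma_6$ is a non zero scalar. This is absurd, because a product of five anticommuting $N$-skew operators is $N$-skew. Hence $d\le5$, and $d=5$ implies $a=2$. Theorem~\ref{thm:one} is proved.\qed

\section{Dimension at least $8$}\label{sec:eight}
\subsection{Contraction with the K\"ahler class}
The following estimate uses that $\omega$ is represented by a parallel form.

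\begin{lmm}\label{lmm:point}
Let $n\ge3$ and $K\in H^2(X,\gs)$. Suppose that $w:=K\omega\in H^{1,3}$ is primitive and non zero. Then
\[
|\la w,jw\ra|<\frac{\nu(K)}{n-2}.
\]
\end{lmm}
\begin{proof}
Denote harmonic representatives by the same letters. By~\eqref{hr}, we must prove that $\|w\|<\|K\|$. Again by~\eqref{hr} we have $\|\omega\|^2=n$, hence $\omega=\lambda\sum_k\ov\theta{}^k\wedge\theta^k$ with $|\lambda|^2=1/2$.

Let $\{\theta_l\}$ be the unitary frame of $\Omega^1_X$ dual to $\{\theta^l\}$ with respect to $\la\,,\ra$. Write $K\theta^k=\sum_l\alpha_{kl}\theta_l$ and $w=\sum_lw_l\theta_l$. Here the $\alpha_{kl}=\alpha_{lk}$ are $(0,2)$-forms and the $w_l$ are $(0,3)$-forms. Let $\iota_k$ be the adjoint of $\ov\theta{}^k\wedge$, and let $B$ be the $\Omega^1_X\otimes\Omega^1_X$-valued $(0,2)$-form with components $B_{kl}:=\iota_kw_l$. Let $B^+$ and $B^-$ be its symmetric and antisymmetric parts. For the pointwise Hermitian product we have
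\[
|B|^2=3|w|^2,\qquad \sum_{k,l}(B_{kl}\,|\,B_{lk})=|w|^2-\Big|\sum_l\ov\theta{}^l\wedge w_l\Big|^2\le|w|^2 .
\]
Hence $|B^+|^2\le2|w|^2$. Since $w$ is the harmonic projection of the form $K\omega$,
\[
\|w\|^2=|(K\omega\,|\,w)_{L^2}|=|\lambda|\cdot|(\alpha\,|\,B^+)_{L^2}|\le\|K\|\cdot\|w\| .
\]

Suppose that equality holds. Then $B^+$ is a constant multiple of $\alpha$, hence it is $\ov\partial$-closed. The $(2,2)$-form $B^-$ is the image of $w$ under a parallel map of bundles of forms, hence it is harmonic. Thus $\ov\partial B=0$. At the center of a normal frame, the $k$-th component of $\ov\partial B$ is
\[
\sum_m\ov\theta{}^m\wedge\iota_k\nabla_{\ov m}w=\nabla_{\ov k}w-\iota_k\ov\partial w=\nabla_{\ov k}w .
\]
So $w$ is a holomorphic section of $\bigwedge^3T_X\otimes\Omega^1_X$, where we identify $(0,3)$-forms with $\bigwedge^3T_X$ via the metric. It is therefore $Sp(n)$-invariant, i.e.~a multiple of $t\omega$. This is impossible, because $w$ is primitive and non zero.
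\end{proof}

\subsection{Planes in $H^{2,1}$}
\begin{prp}\label{prp:plane}
Let $P\subset H^{2,1}$ be a $j$-stable subspace of dimension $2$, and let $Y:=\gamma_\omega P$. Suppose that there is a subspace $V'\subset V$ of dimension $2$ or $3$, containing $\omega$, such that
\begin{enumerate}
\item $\gamma_eP\subset Y$ for all $e\in V'$, and
\item $\la\gamma_fP,Y\ra=0$ for all $f\in V$ orthogonal to $V'$.
\end{enumerate}
Then $n\le3$.
\end{prp}
\begin{proof}
We may assume that $n\ge3$. Choose a unit vector $e'\in V'$ orthogonal to $\omega$. The operator $\gamma_\omega^{-1}\gamma_{e'}$ preserves $P$, has square $-\Id$ and commutes with $j$. Let $x_1\in P$ be a unit eigenvector with eigenvalue $i$, and let $x_2:=\eta\,jx_1$, so that $N_{12}=1$. The endomorphisms of $P$ commuting with $j$ form a quaternion algebra $\HH$. In the basis $x_1,x_2$, it is spanned over the reals by $\Id$ and
\[
A_1=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
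A_2=\begin{pmatrix}0&i\\i&0\end{pmatrix},\qquad
A_3=\begin{pmatrix}i&0\\0&-i\end{pmatrix}.
\]
Let $U:=\gamma_\omega\HH\subset\Hom(P,Y)$, with the quadratic form $|h|^2:=-2\la hx_1,hx_2\ra$. By hypothesis~(1), $\gamma_e|_P\in U$ for $e\in V'$, and by~\eqref{ede} we have $|\gamma_eA|^2=\la e,e\ra\det A$ for $A\in\HH$. Thus $U$ is a Euclidean space of dimension $4$, which contains $V'$ isometrically. For every unit vector $e\in V'$, the elements $\gamma_e,\gamma_eA_1,\gamma_eA_2,\gamma_eA_3$ form an orthonormal basis of $U$.

For $h\in U$ let
\[
\Phi(h):=D_1(hx_2)-D_2(hx_1)\in H^{1,3},\qquad Q(h):=\la\Phi(h),\Phi(h)\ra .
\]
We have $j\Phi(h)=-\Phi(h)$, so $Q$ is a real quadratic form. For $f\in V$,
\begin{equation}\label{fphi}
\la f,\Phi(h)\ra=\la\gamma_fx_1,hx_2\ra+\la hx_1,\gamma_fx_2\ra .
\end{equation}
This is minus the scalar product of $\gamma_f$ and $h$ if $f\in V'$, and it vanishes if $f\perp V'$, by hypothesis~(2). Let $U'\subset U$ be the orthogonal complement of $V'$. For $h\in U'$ the class $\Phi(h)$ is primitive by~\eqref{fphi}. Hence $Q\le0$ on $U'$, by~(b).

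Now let $e\in V'$ be a unit vector. Then $\Phi(\gamma_e)=Me$ and $\Phi(\gamma_eA_r)=L_re$, where
\[
L_1=-(D_1^2+D_2^2),\qquad L_2=i(D_1^2-D_2^2),\qquad L_3=-iK_{12}.
\]
Expanding both sides, one finds that $3M^2+L_1^2+L_2^2+L_3^2=2\Theta$. Since $M$ is self-adjoint and the $L_r$ are skew-adjoint, Item~(5) of Proposition~\ref{prp:quartic} gives $\sum_rQ(\gamma_eA_r)=3Q(\gamma_e)$. In other words $Q(\gamma_e)=\frac14\Tr Q$ for every unit vector $e\in V'$. Therefore
\[
\Big(1-\frac{\dim V'}{4}\Big)\Tr Q=\Tr(Q|_{U'})\le0 .
\]
As $\dim V'<4$, we conclude that $Q(\gamma_{e'})\le0$.

By our choice of $x_1$ we have $\gamma_{e'}|_P=\gamma_\omega A_3$. Hence, by~\eqref{fphi},
\[
L_3\omega=\Phi(\gamma_{e'})=-te'+w,
\]
with $w$ primitive and $jw=-w$. The inequality $Q(\gamma_{e'})\le0$ says that $\la w,w\ra\le-1$.

Let $K:=L_3+e'\curlywedge\omega$. Then $K\omega=w$ and $jK=K$. We have $\str(L_3^2)=-4$ by~\eqref{polar}, and $\str(L_3\cdot(e'\curlywedge\omega))=2$ by~\eqref{test}. Thus $\nu(K)=4-4+2=2$. Lemma~\ref{lmm:point} now gives $1<2/(n-2)$, i.e.~$n\le3$.
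\end{proof}

\subsection{Proof of the second main result}
Let $n\ge4$. By Theorem~\ref{thm:one}, we must exclude $d=2$, $d=3$ and $(d,a)=(4,2)$. In each case we find a non zero $x\in S_+$ such that the span $P$ of $x$ and $jx$ contradicts Proposition~\ref{prp:plane}. Hypothesis~(1) of that proposition holds for $e_r$ if $\Gamma_rP=P$, and hypothesis~(2) holds for $e_r$ if $N(P,\Gamma_rP)=0$.

If $d=2$, take any $x$, and $V'=V$.

If $d\ge3$, then $\rho:=\Gamma_3j$ is an antilinear, antiunitary involution of $S_+$. Its fixed locus $S_+^\rho$ is a Euclidean space of real dimension $a$. For $x\in S^\rho_+$ we have $jx=-\Gamma_3x$, so $P$ is stable under $\Gamma_2$ and $\Gamma_3$. This settles the case $d=3$, with $V'=V$.

Lastly, let $(d,a)=(4,2)$. The operator $\chi:=\Gamma_2\Gamma_3\Gamma_4$ is a unitary involution which commutes with $j$ and with each $\Gamma_r$. We claim that $\chi\ne\pm\Id$. Otherwise $\gamma_{e_3}^\dagger\gamma_{e_4}=-\Gamma_3\Gamma_4=\pm\Gamma_2$, and the class $K$ of Subsection~\ref{subsec:first} satisfies both $\la e_1,Ke_2\ra=ia$ and $\la e_3,Ke_4\ra=\pm ia$. Bessel's inequality for $e_1\curlywedge e_2$ and $e_3\curlywedge e_4$ then gives $2a^2+2a^2\le4a$, contradicting $a=2$.

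Thus $\chi$ acts on the Euclidean plane $S_+^\rho$ as a reflection, and there is a non zero $x\in S_+^\rho$ orthogonal to $\chi x$. Then $\Gamma_4P=\chi P$ and $N(P,\chi P)=0$. We take for $V'$ the span of $e_1,e_2,e_3$. This proves Theorem~\ref{thm:two}.\qed

\begin{proof}[Proof of Corollary~\ref{crl:ks}]
By Theorems~\ref{thm:one} and~\ref{thm:two}, $(b_2,b_3)$ is $(7,8)$ or $(6,4)$. The Lie algebra $\so(H^2(X;\QQ),q_X)$ acts on each $H^k(X;\QQ)$, and its complexification contains the operator $h$ which is multiplication by $(p-q)/2$ on $H^{p,q}$, see~\cite{LL} and~\cite[\S2]{GKLR}. The eigenvalues of $h$ on $H^3$ are $\pm\frac12$. By invariance under the Weyl group, all coordinates of all weights of $H^3$ are $\pm\frac12$. Counting dimensions, $H^3(X;\CC)$ is the spin representation of $\so_7$ in the first case, and a half-spin representation of $\so_6$ in the second.

Let $T:=c_1(L)^\perp\subset H^2(X;\QQ)$. As a representation of $\so(T_\CC)$, the space $H^3(X;\CC)$ is the sum of the two half-spin representations of $\so_6$ in the first case, and the spin representation of $\so_5$ in the second. In both cases the even Clifford algebra $C^+(T_\CC)$ is the sum of four copies of it. Hence $C^+(T)\cong H^3(X;\QQ)^{\oplus4}$ as rational representations of $\so(T)$. Up to a Tate twist, the Hodge structures on both sides are defined by $h\in\so(T_\CC)$. This gives the isogeny.

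Suppose that $b_2=7$, and let $z\in C^+(T)$ be the product of the vectors of an orthogonal basis of $T$. Then $z$ is central and $z^2=-\det(q_X|_T)$. This number is negative, because $T$ has signature $(2,4)$, and it equals $-\delta\,q_X(L)$ modulo squares. The element $z$ acts on $H^3(X;\QQ)$ as a Hodge endomorphism. Its eigenspaces are the half-spin representations, and on each of them $h$ has eigenvalues $\pm\frac12$ with multiplicity $2$. Thus $J^3(X)$ is of Weil type.
\end{proof}

\section{A bound for arbitrary $b_2$}\label{sec:curv}
If $d=1$, the class $e_1\curlywedge e_2$ is not available. We replace it by a class built from the Atiyah bracket.

\subsection{Curvature tensors}
We recall some formulae for algebraic curvature tensors on a quadratic space of dimension $m$. Sums are over an orthonormal basis. Let
\[
(R,R'):=\tfrac14\sum R_{pqrs}R'_{pqrs},\qquad (\Ric R)_{pr}:=\sum_qR_{pqrq}.
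\]
Two symmetric endomorphisms $A,B$ define the curvature tensor
\[
(A\odot B)_{pqrs}:=\tfrac12(A_{pr}B_{qs}+B_{pr}A_{qs}-A_{ps}B_{qr}-B_{ps}A_{qr}).
\]
We let $R_0$ be the traceless (Weyl) part of $R$. Then
\begin{align}
2\Ric(A\odot B)&=A\Tr B+B\Tr A-AB-BA,\label{ric}\\
4(A\odot B,A'\odot B')&=\Tr(AA')\Tr(BB')+\Tr(AB')\Tr(BA')\label{kn}\\
&\qquad-\Tr(AA'BB')-\Tr(AB'BA'),\notag\\
(R_0,R'_0)&=(R,R')-\frac{\Tr(\Ric R\,\Ric R')}{m-2}+\frac{\Tr\Ric R\cdot\Tr\Ric R'}{2(m-1)(m-2)}.\label{weyl}
\end{align}
These identities involve only permutations and contractions of indices. Hence they hold for forms with values in tensor powers of $\Omega^1_X$, provided we insert Koszul signs, replace $\Tr$ by $\str$, and set $m=\str\Id=-2n$.

The only $Sp(n)$-invariant curvature tensors are the multiples of $\Id\odot\Id$, whose square is $n(2n+1)>0$. So every traceless curvature tensor in $H^2(X,(\Omega^1_X)^{\otimes4})$ is primitive. By Proposition~\ref{prp:hr}, the pairing $(\,,)$ is \emph{negative definite} on those which are fixed by $j$.

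\subsection{Proof of the third main result}
Let $x_1,\dots,x_{2a}$ be an orthonormal basis of $H^{2,1}$ with $x_{2k}=\eta\,jx_{2k-1}$. It is a symplectic basis for $N$. Define two elements of $H^2(X,(\Omega^1_X)^{\otimes4})$ by
\[
R(p,q,r,s):=-\la b(p,q),b(r,s)\ra,\qquad S:=\sum_{k=1}^aD_{2k-1}\odot D_{2k}.
\]
Both are curvature tensors, the first one by the Jacobi identity. We have $\Ric R=C$. The class $S$ is fixed by $j$. So is $R$, because $jR$ is a multiple of $R$ and $jC=C\ne0$. We will apply the Cauchy--Schwarz inequality to $R_0$ and $S_0$. Let
\[
\Delta:=4(n+1)(2n+1),\qquad M_k:=D_{2k-1}D_{2k}-D_{2k}D_{2k-1},\qquad Z:=\sum_kM_k .
\]

\emph{The square of $R_0$.} By invariance of $\la\,,\ra$ we have $(R,R)=\frac14\str(C^2)$. Thus~\eqref{weyl} gives
\begin{equation}\label{rrex}
\Delta\,(R_0,R_0)=(n+3)(2n+1)\str(C^2)+4\kappa^2 .
\end{equation}
Consider the form $\str(AB)$ on $j$-invariant self-adjoint classes of degree $2$. By Proposition~\ref{prp:hr} it is negative on $t\Id$, and positive definite on the orthogonal complement. Let $A:=t\Id-\omega\la\omega,\cdot\ra$. Then $\str(A^2)=-(2n+1)$, and $\str(CA)=2\kappa$ by Lemma~\ref{lmm:atiyah}. Since the form is positive definite on $A^\perp$, we get $\str(C^2)\ge-4\kappa^2/(2n+1)$. (This is a weak form of an inequality of Sawon~\cite{Sa} and Beckmann--Song~\cite{BS}.) Hence
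\begin{equation}\label{rr}
0\le-\Delta\,(R_0,R_0)\le4(n+2)\kappa^2 .
\end{equation}

\emph{The product of $R_0$ and $S_0$.} By~\eqref{ric}, $\Ric S=-Z/2$. By Proposition~\ref{prp:quartic}, $\str Z=4a(n-1)$ and $\str(CZ)=-2a\kappa$. Item~(2) of Lemma~\ref{lmm:atiyah} gives $(R,D_g\odot D_h)=\frac12\str(CD_gD_h)$, so that $(R,S)=\frac14\str(CZ)$. By~\eqref{weyl} we get
\begin{equation}\label{rs}
\Delta\,(R_0,S_0)=-2a\kappa(2n-1)(n+2).
\end{equation}

\emph{The square of $S_0$.} Let $F_{ghkl}:=\str(D_gD_hD_kD_l)$. This number changes sign under a cyclic rotation of the indices, and is unchanged when their order is reversed. We have $F_{1122}=-2$. If $a\ge2$, we also have
\begin{align*}
F_{1234}+F_{1243}&=0,\\
F_{1324}-F_{1243}&=-2,\\
(n-1)^2+F_{1234}-F_{1243}-F_{1324}&=(n-2)(n-3).
\end{align*}
The first two equations are~\eqref{polar} for $K_{12}K_{34}$ and $K_{13}K_{24}$. The third follows from Lemmas~\ref{lmm:wick} and~\ref{lmm:conj}, applied to $x_1x_2x_3x_4$. Thus
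\[
F_{1234}=-F_{1243}=1-n,\qquad F_{1324}=-F_{1423}=n-3 .
\]
It follows that $\str(M_1M_2)=-4(n-1)$, while $\str(M_1^2)=-4$. By~\eqref{kn},
\begin{align*}
4(D_1\odot D_2,D_1\odot D_2)&=\str(D_1D_2)\str(D_2D_1)+F_{1122}-F_{1221}=-4(n-1)^2-4,\\
4(D_1\odot D_2,D_3\odot D_4)&=F_{1324}-F_{1423}=2(n-3).
\end{align*}
The same formulae hold for all pairs of the basis, hence
\begin{align*}
\str(Z^2)&=-4a-4a(a-1)(n-1),\\
(S,S)&=-a\big((n-1)^2+1\big)+\tfrac12a(a-1)(n-3).
\end{align*}
Substituting in~\eqref{weyl}, we get
\begin{equation}\label{ss}
-\Delta\,(S_0,S_0)=2a\big((2n+1)(2n^3-n^2-3n+3)-an(2n^2-3n-11)\big).
\end{equation}

\emph{Conclusion.} We have $(R_0,S_0)^2\le(R_0,R_0)(S_0,S_0)$. Insert~\eqref{rr}, \eqref{rs} and~\eqref{ss}, and divide by $4a(n+2)\kappa^2$. The result is
\[
a\,(n-2)(8n^2+14n-1)\le8n^4-14n^2+6n+6 .
\]
For $a=n+2$, the left hand side minus the right hand side equals $14n^3-19n^2-62n-2$, which is positive for $n\ge3$. Therefore $a\le n+1$, and Theorem~\ref{thm:three} follows.\qed

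\subsection{An example}
The generalized Kummer fourfold provides a check on the constants of this section. Here $n=2$, $a=2$ and $d=5$. The class $c$ is proportional to the dual of $q_X$, so $C$ is a multiple of $t\Id-\sum_{r=1}^5e_r\la e_r,\cdot\ra$, and $\str(C^2)=-4\kappa^2/9$. Formulae~\eqref{rrex}, \eqref{rs} and~\eqref{ss} give
\[
\Delta\,(R_0,R_0)=-\tfrac{64}{9}\kappa^2,\qquad \Delta\,(R_0,S_0)=-48\kappa,\qquad \Delta\,(S_0,S_0)=-324 .
\]
Since $48^2=\frac{64}{9}\cdot324$, the Cauchy--Schwarz inequality is an equality, and $R_0$ is proportional to $S_0$.

\end{document}
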